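\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Endomorphisms of compact complex manifolds]{Structure of compact complex manifolds admitting an int-amplified endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
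We prove a structure theorem for compact complex manifolds with an int-amplified endomorphism, in every dimension, with no K\"ahler assumption and no restriction on the ramification. The logarithmic relative tangent sheaf of the algebraic reduction is a vector bundle, which becomes an iterated extension of trivial line bundles on a finite \'etale cover. A general fibre has a Zariski open subset uniformized by an affine space. As an application, such a manifold is Moishezon and rationally connected exactly when its augmented irregularity vanishes.

Two results of independent interest enter the proof. First, a compact complex manifold with a meromorphic self-map of dominant topological degree has virtually nilpotent fundamental group. Second, a coherent sheaf isomorphic to its pullback under an int-amplified endomorphism is locally free and virtually unipotent.
\end{abstract}

\maketitle

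\section{Introduction}

\subsection{Int-amplified endomorphisms beyond the K\"ahler setting}

Meng \cite{Men20} and Yoshikawa \cite{Yos21} showed that a projective manifold with an int-amplified endomorphism is built from an abelian variety and varieties of Fano type. Matsumura and Zhong \cite{MZ26} extended this to compact K\"ahler manifolds, and to klt K\"ahler varieties. Their idea is that the endomorphism makes the tangent sheaf weakly positively curved. They pass from this positivity to a structure theorem by means of rational curves, the MRC fibration and the K\"ahler MMP.

The classical non-K\"ahler manifolds of Hopf, Calabi--Eckmann and Kodaira also carry such endomorphisms. They contain no rational curves, and no finite \'etale cover of them is a torus, so both the conclusion and the tools of the K\"ahler theory are lost. Previous work in this setting includes the classification of surfaces with a non-invertible endomorphism \cite{FN05}, the construction of equilibrium measures \cite{Vu20}, and the recent classification of holomorphic expanding maps \cite{Zha26}, which are unramified. Here we treat ramified maps in every dimension.

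\begin{definition}\label{d:int}
A holomorphic self-map $f$ of a compact complex manifold $X$ is \emph{int-amplified} if there are a positive definite smooth $(1,1)$-form $\omega$ and a smooth real function $u$ such that
\[
f^*\omega-\omega+dd^cu>0 .
\]
\end{definition}

This is the usual condition with the closedness of $\omega$ dropped. On a K\"ahler manifold it gives the usual notion; see Subsection \ref{ss:int}.

We replace the MRC fibration by the algebraic reduction $X\dashrightarrow Y$. Thus $Y$ is a projective manifold with the same field $\cM(X)$ of meromorphic functions as $X$. A prime divisor of $X$ is \emph{horizontal} if it dominates $Y$. By a theorem of Fischer and Forster \cite{FF79}, there are only finitely many horizontal prime divisors. Let $D$ be their sum, and let
\[
E_X\subseteq T_X
\]
be the sheaf of vector fields that annihilate $\cM(X)$ and are tangent to $D$. It is reflexive of rank $e\coloneqq\dim X-\dim Y$.

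\begin{theorem}\label{t:main}
Let $f$ be an int-amplified endomorphism of a compact complex manifold $X$.
\begin{enumerate}
\item The sheaf $E_X$ is locally free, and $df$ induces an isomorphism $E_X\cong f^*E_X$.
\item After an $f$-equivariant finite \'etale cover, there is a flag
\[
0=E_0\subset E_1\subset\dots\subset E_e=E_X
\]
of $f$-invariant subbundles, closed under the Lie bracket, with $E_i/E_{i-1}\cong\cO_X$. The differential acts on $E_i/E_{i-1}$ by a constant $\lambda_i$, and $|\lambda_1|\geq\dots\geq|\lambda_e|>1$.
\item A general fibre of the algebraic reduction has a dense Zariski open subset which is a leaf of $E_X$ and whose universal cover is $\C^e$.
\end{enumerate}
\end{theorem}

In particular, either $X$ is Moishezon, or a finite \'etale cover of $X$ has a non-zero holomorphic vector field.

\subsection{Applications and ingredients of Theorem \ref{t:main}}

Let $\widehat q(X)$ be the supremum of $h^1(X',\cO_{X'})$ over the finite \'etale covers $X'$ of $X$. The first application is an algebraicity criterion.

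\begin{theorem}\label{t:irr}
Let $X$ be a compact complex manifold with an int-amplified endomorphism. Then $\widehat q(X)=0$ if and only if $X$ is bimeromorphic to a rationally connected projective manifold.
\end{theorem}

If $X$ is moreover K\"ahler and $\widehat q(X)=0$, then $X$ is projective, hence of Fano type by \cite[Corollary 1.4]{Yos21}. So we recover the smooth case of \cite[Corollary 1.4]{MZ26} without the K\"ahler MMP. The next statement is the counterpart of \cite[Proposition 3.2]{MZ26}.

\begin{corollary}\label{c:nil}
Let $f$ be an int-amplified endomorphism of a compact complex manifold $X$ with $K_X$ pseudo-effective. Then $X$ is a complex infra-nilmanifold and $f$ is an affine expanding map.
\end{corollary}

The first ingredient of Theorem \ref{t:main} concerns a much larger class of maps. A dominant meromorphic self-map $f$ of degree $d$ of a compact complex $n$-fold has \emph{dominant topological degree} if
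\begin{equation}\label{e:dom}
\limsup_{k\to\infty}\Big(\int_X (f^k)^*\omega^{n-1}\wedge\omega\Big)^{1/k}<d
\end{equation}
for one, and hence every, positive definite $(1,1)$-form $\omega$.

\begin{theorem}\label{t:pi}
If a compact complex manifold $X$ has a meromorphic self-map of dominant topological degree, then $\pi_1(X)$ is virtually nilpotent.
\end{theorem}

For expanding maps this is the theorem of Franks and Gromov \cite{Fra70,Gro81}. Theorem \ref{t:pi} allows critical points, attracting cycles and indeterminacy. The second ingredient is an analogue in characteristic zero of the theorem of Lange and Stuhler \cite{LS77} on Frobenius-periodic bundles.

\begin{theorem}\label{t:flat}
Let $f$ be an int-amplified endomorphism of a compact complex manifold $X$. Let $E$ be a coherent sheaf with an isomorphism $\iota\colon E\to f^*E$. Then $E$ is locally free. After an $f$-equivariant finite \'etale cover, it has a filtration by $\iota$-invariant subbundles with trivial quotients.
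\end{theorem}

\begin{remark}[Strategy]
The averaging construction of \cite[Theorem 3.1]{MZ26} does not need $\omega$ to be closed. For an invariant bundle it gives almost semipositive metrics on the bundle and on its dual. A limit of these metrics produces a unitary flat subsheaf, and Theorem \ref{t:pi} turns this into a section on a finite cover. This proves Theorem \ref{t:flat}. That theorem applies to $E_X$ because, along the fibres of the algebraic reduction, $f$ can ramify in codimension one only on $D$.
\end{remark}

\subsection{Further questions and examples}

The examples in Section \ref{s:ex} show that ``nilpotent'' cannot be replaced by ``abelian'' in Theorem \ref{t:pi}, and that the extensions in Theorem \ref{t:flat} need not split. They also show that finiteness of $\pi_1(X)$ cannot replace $\widehat q(X)=0$ in Theorem \ref{t:irr}.

Our results describe the non-algebraic part of $X$, and they fall short of a complete classification. We do not address whether the rationally connected part is toric \cite[Question 4.4]{Fak03}, nor \cite[Problem 1.10]{MZ26}. We also leave the following open.

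\begin{prob}
Is every holomorphic self-map of dominant topological degree int-amplified? Is a manifold with an int-amplified endomorphism and non-zero Euler characteristic Moishezon?
\end{prob}

Section \ref{s:not} collects conventions and estimates for inverse branches. Theorems \ref{t:pi} and \ref{t:flat} are proved in Sections \ref{s:pi} and \ref{s:flat}. Section \ref{s:main} contains the proofs of Theorem \ref{t:main} and Corollary \ref{c:nil}, and Section \ref{s:irr} that of Theorem \ref{t:irr}.

\section{Notation and terminology}\label{s:not}

\subsection{Quasi-psh functions and degrees}

Throughout, $X$ is a compact connected complex manifold of dimension $n\geq1$. The letter $C$ denotes positive constants independent of the number $k$ of iterations. We fix a \emph{Gauduchon form} $\Omega$, that is, a positive definite $(n-1,n-1)$-form with $dd^c\Omega=0$ \cite{Gau77}.

The degree $\deg L=\int_Xc_1(L,h)\wedge\Omega$ of a line bundle is independent of the metric $h$. It is non-negative if $L$ is \emph{pseudo-effective}, that is, has a singular metric of semipositive curvature. By Lelong's inequality, the degrees of non-zero effective divisors have a positive lower bound. We use the following standard facts; see \cite{Dem12}.

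\begin{itemize}
\item[(F1)] There is $C_0$ such that a quasi-psh function $v$ on $X$ with $dd^cv\geq-\varepsilon\omega$ has Lelong numbers at most $C_0\varepsilon$. This follows from the $L^1$-compactness of normalized $\omega$-psh functions.
\item[(F2)] For a non-zero coherent ideal with local generators $g_a$, there is a quasi-psh function $v\leq0$ on $X$, smooth off the zero set of the ideal, with $v=\log\sum|g_a|^2+O(1)$ locally.
\item[(F3)] If $\Psi$ is psh, the set of points near which $e^{-\Psi}$ is not integrable is analytic and contained in $\{\Psi=-\infty\}$.
\end{itemize}

\subsection{Int-amplified endomorphisms}\label{ss:int}

Let $f,\omega,u$ be as in Definition \ref{d:int}. Then $f^*\omega+dd^cu\geq r\omega$ for some $r>1$. Setting $u_1=u$ and $u_{k+1}=u_k\circ f+r^ku$, we get
\begin{equation}\label{e:amp}
(f^k)^*\omega+dd^cu_k\geq r^k\omega .
\end{equation}

\begin{lemma}\label{l:basic}
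Let $f$ be int-amplified.
\begin{enumerate}
\item The map $f$ is finite and surjective, hence flat. If $d$ is its degree, then $\int_X(f^k)^*\Omega\wedge\omega\leq C(d/r)^k$. In particular, \eqref{e:dom} holds.
\item Every finite \'etale cover of $X$ is dominated by an $f$-equivariant one, that is, by one to which $f$ lifts. The lift is int-amplified.
\item If $L$ is a pseudo-effective line bundle and $L\cong f^*L\otimes\cO_X(R)$ with $R$ effective, then $R=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $u$ is strictly psh on every fibre of $f$, so the fibres are finite by the maximum principle. For the estimate, integrate \eqref{e:amp} against the $dd^c$-closed form $(f^k)^*\Omega$.

(2) We argue as in \cite[Theorem 1.6]{MZ26}. Let $\varphi$ be an endomorphism of $\pi_1(X)$ induced by $f$, and let $H$ be a subgroup of finite index. The subgroups $\varphi^{-i}(H)$, $i\geq0$, have bounded index, so there are finitely many of them. Their intersection has finite index and is mapped into itself by $\varphi$. Thus $f$ lifts to the corresponding cover, and we pull back $\omega$ and $u$.

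(3) We have $\deg L=\deg(f^k)^*L+\sum_{j<k}\deg(f^j)^*R$. If $R\neq0$, the right-hand side tends to infinity.
\end{proof}

On a K\"ahler manifold, \eqref{e:dom} is equivalent to the usual int-amplified condition \cite[Proposition 2.10]{MZ26}. That condition implies Definition \ref{d:int} by the $dd^c$-lemma. So all three notions agree there.

\subsection{Contraction of inverse branches}

Let $f$ be meromorphic and satisfy \eqref{e:dom}. Outside a proper analytic subset, $f^k$ has $d^k$ local inverse branches $\psi_j$. Put $\mathcal E_k=d^{-k}\sum_j\|d\psi_j\|^2$. A change of variables gives, for some $r>1$,
\begin{equation}\label{e:energy}
\int_X\mathcal E_k\,\omega^n\leq Cd^{-k}\int_X(f^k)^*\omega^{n-1}\wedge\omega\leq Cr^{-k}.
\end{equation}
In the rest of this subsection $f$ is int-amplified, and $\Lambda\coloneqq d^{-1}f_*$ acts on currents.

\begin{lemma}\label{l:H1}
All eigenvalues of $f^*$ on $H^1(X,\C)$ and on $H^1(X,\cO_X)$ have modulus greater than one.
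\end{lemma}

\begin{proof}
On both spaces $\Lambda$ is the inverse of $f^*$. For a smooth $1$-form $\alpha$ we have $|\Lambda^k\alpha|\leq C\mathcal E_k^{1/2}$, so $\Lambda^k\alpha\to0$ in $L^1$. By Poincar\'e and Serre duality, $\Lambda^k\to0$ on both spaces.
\end{proof}

The next lemma adapts the Sobolev estimates used to construct equilibrium measures; compare \cite{DS10,Vu20}.

\begin{lemma}\label{l:branch}
Let $Z\subsetneq X$ be analytic. There are a compact set $K\subseteq X\setminus Z$ and $\rho<1$ with the following property. For almost every $y\in X$ and all large $k$, some inverse branch $\psi$ of $f^k$ near $y$ satisfies $\psi(y)\in K$ and $\|d\psi(y)\|\leq\rho^k$.
\end{lemma}

\begin{proof}
Take $v$ as in (F2) for the ideal of $Z$, rescaled so that $dd^cv\geq-\omega$. Let $\eta\colon\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Let $\kappa$ be smooth, convex and constant near $-\infty$, with $0\leq\kappa'\leq1$, and with $\kappa''>0$ on $[-2,-1]$. For $t>0$ the function $\chi=\eta(v/t)$ satisfies
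\[
d\chi\wedge d^c\chi\leq C\big(dd^c\kappa(v/t)+t^{-1}\omega\big),
\]
with $C$ independent of $t$.

The function $\chi_k=\Lambda^k\chi$ is continuous, and smooth off a proper analytic subset. The Cauchy--Schwarz inequality and Lemma \ref{l:basic}(1) give
\[
\|d\chi_k\|_{L^2}^2\leq Cd^{-k}\int_X d\chi\wedge d^c\chi\wedge(f^k)^*\Omega\leq Ct^{-1}r^{-k}.
\]
Let $m_k$ be the mean of $\chi_k$ for a smooth positive probability measure $dV$. By the Poincar\'e inequality, $\|\chi_k-m_k\|_{L^2}\leq Ct^{-1/2}r^{-k/2}$. Hence
\[
|m_{k+1}-m_k|=\Big|\int_X(\chi_k-m_k)\,d^{-1}f^*dV\Big|\leq Ct^{-1/2}r^{-k/2}.
\]
Since $m_0\to1$ as $t\to\infty$, we can fix $t$ with $m_k\geq3/4$ for all $k$.

By the Borel--Cantelli lemma, for almost every $y$ and all large $k$ we have $\chi_k(y)\geq1/2$ and $\mathcal E_k(y)\leq r^{-k/2}$. So at least half of the branches send $y$ into $K\coloneqq\operatorname{supp}\chi$, and at least two thirds satisfy $\|d\psi(y)\|^2\leq3r^{-k/2}$. Any $\rho\in(r^{-1/4},1)$ works.
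\end{proof}

\section{Polynomial growth of fundamental groups: Proof of Theorem \ref{t:pi}}\label{s:pi}

Franks' argument for expanding maps uses that every lift of a loop is shorter than the loop. We observe that one short lift is enough, and we find one by averaging.

\begin{proof}[Proof of Theorem \ref{t:pi}]
Choose smooth loops $c_1,\dots,c_m$ generating $\pi_1(X)$, and let $\beta(R)$ be the number of elements of word length at most $R$. There is a constant $C_1$ such that, at any base point, the loops of Riemannian length at most $\ell$ represent at most $\beta(C_1\ell+C_1)$ classes.

Since $X$ is orientable, we can choose orthonormal frames $\phi_i(t)$ along $c_i$ which all start and end at one fixed frame. For $z$ in a small ball $B\subset\mathbb R^{2n}$, put
\[
c_i^z(t)=\exp_{c_i(t)}(\phi_i(t)z).
\]
For fixed $z$ these loops have a common base point, and they form a generating set with the same growth function $\beta$. For fixed $t$, the map $z\mapsto c_i^z(t)$ is an open embedding with uniformly bounded distortion.

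Fix $k$. A proper analytic subset has real codimension at least two. So, for almost every $z$, all $c_i^z$ lie in a Zariski open set over which $f^k$ is an unramified covering of degree $d^k$. Let $\ell_i(z)$ be the average length of the $d^k$ lifts of $c_i^z$. By Fubini's theorem and \eqref{e:energy},
\[
\int_B\sum_i\ell_i(z)\,dz\leq C\int_X\mathcal E_k^{1/2}\,\omega^n\leq Cr^{-k/2}.
\]
We may therefore fix $k$ and $z$ such that $\ell_i(z)\leq1/(2C_1)$ for all $i$.

Let $y$ be the base point of the $c_i^z$, and let $x_1,\dots,x_{d^k}$ be its preimages. The domain of definition $U$ of $f^k$ has complement of complex codimension at least two. Thus $f^k$ induces a homomorphism
\[
\varphi\colon\pi_1(X,x_1)=\pi_1(U,x_1)\to\pi_1(X,y).
\]
Choose paths $\alpha_j$ in $U$ from $x_1$ to $x_j$, and let $b_j\in\pi_1(X,y)$ be the class of $f^k\circ\alpha_j$.

Let $w$ be a concatenation of at most $R$ of the loops $c_i^z$ and their inverses. Path lifting permutes the points $x_j$, so the average length of the lifts of $w$ is at most $R/(2C_1)$. Choose a lift $\widetilde w$ of at most this length, say from $x_j$ to $x_l$. Then
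\[
[w]=b_j^{-1}\cdot\varphi\big([\alpha_j\,\widetilde w\,\alpha_l^{-1}]\big)\cdot b_l .
\]
It follows that $\beta(R)\leq d^{2k}\beta(R/2+C_2)$, with $C_2$ independent of $R$. Hence $\beta$ grows at most polynomially. By Gromov's theorem \cite{Gro81}, $\pi_1(X)$ is virtually nilpotent.
\end{proof}

\section{Positivity and flatness of invariant sheaves: Proof of Theorem \ref{t:flat}}\label{s:flat}

From now on $f$ is int-amplified.

\subsection{Averaging}

\begin{lemma}\label{l:free}
A coherent sheaf $E$ with $E\cong f^*E$ is locally free.
\end{lemma}

\begin{proof}
Let $I$ be the first non-zero Fitting ideal of $E$. Its zero set is the locus where $E$ is not locally free. Fitting ideals commute with pullback, so $f^{-1}I\cdot\cO_X=I$. Take $v$ as in (F2) for $I$, with $dd^cv\geq-C\omega$. Then $v\circ f^k-v$ is bounded for each $k$. Put $\varepsilon_k=Cr^{-k}$. By \eqref{e:amp},
\[
dd^c(v+\varepsilon_ku_k)\geq-\varepsilon_k(f^k)^*\omega .
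\]
So $v_k=\Lambda^k(v+\varepsilon_ku_k)$ satisfies $dd^cv_k\geq-\varepsilon_k\omega$, and $v_k-v$ is bounded. By (F1), all Lelong numbers of $v$ vanish. Hence $I=\cO_X$.
\end{proof}

The following is the construction of \cite[Theorem 3.1]{MZ26}. Applied to $df$, it shows that $T_X$ is weakly positively curved also when $X$ is not K\"ahler.

\begin{proposition}\label{p:pos}
Let $E$ be a vector bundle with a generically bijective morphism $\iota\colon E\to f^*E$. There are continuous semipositive Hermitian forms $q_k$ on $E^\vee$, positive definite on dense Zariski open sets, and numbers $\varepsilon_k\to0$, such that
\[
dd^c\log q_k(\sigma)\geq-\varepsilon_k\omega
\]
for every local holomorphic section $\sigma\not\equiv0$ of $E^\vee$.
\end{proposition}

\begin{proof}
A smooth metric $q_0$ on $E^\vee$ satisfies $dd^c\log q_0(\sigma)\geq-C\omega$ for some $C$. Let $\iota_k^\vee\colon(f^k)^*E^\vee\to E^\vee$ be the transpose of the $k$-th iterate of $\iota$. Put $\varepsilon_k=Cr^{-k}$ and
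\[
q_k(\sigma)=(f^k)_*W,\qquad W=e^{\varepsilon_ku_k}\,q_0\big(\iota_k^\vee(f^k)^*\sigma\big).
\]
By \eqref{e:amp}, $dd^c\log W\geq-\varepsilon_k(f^k)^*\omega$. Off the branch locus, $q_k(\sigma)$ is therefore locally a finite sum of functions whose logarithms have $dd^c\geq-\varepsilon_k\omega$. This inequality passes to the logarithm of the sum. It extends across the branch locus because $q_k(\sigma)$ is continuous.
\end{proof}

\begin{lemma}\label{l:zero}
Let $E$ be a vector bundle with $E\cong f^*E$. A non-zero morphism from a unitary flat line bundle $L$ to $E$ vanishes nowhere. Up to isomorphism, only finitely many such $L$ admit one.
\end{lemma}

\begin{proof}
Proposition \ref{p:pos} for $E^\vee$ gives forms $q_k$ on $E$. For a non-zero $\sigma\colon L\to E$, the flat metric makes $\log q_k(\sigma)$ a global function with $dd^c\geq-\varepsilon_k\omega$. At a zero of $\sigma$, its Lelong number would have a positive lower bound independent of $k$. This contradicts (F1).

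Let $\sigma_i\colon L_i\to E$, $1\leq i\leq m$, be non-zero, with the $L_i$ pairwise non-isomorphic. We show by induction that $\sigma_1\wedge\dots\wedge\sigma_m\neq0$, so that $m\leq\operatorname{rk}E$. By the first part, applied to $\bigwedge^{m-1}E$, the section $\sigma_1\wedge\dots\wedge\sigma_{m-1}$ vanishes nowhere. If the full wedge product were zero, $\sigma_m$ would factor through $\bigoplus_{i<m}L_i$. This would give a non-zero morphism $L_m\to L_i$, hence an isomorphism, a contradiction.
\end{proof}

\subsection{A flat subsheaf}

The next proof follows a familiar pattern, in which the kernel of a limit of metrics defines a subsheaf; compare \cite{UY86,DPS94,HIM22}. Its last step is Raufi's regularization argument \cite{Rau15}.

\begin{proposition}\label{p:sub}
Let $E\neq0$ be a vector bundle with $E\cong f^*E$. Then $E$ has a non-zero subsheaf isomorphic to a unitary flat bundle.
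\end{proposition}

\begin{proof}
\emph{Step 1: the limit.} Rescale the forms of Proposition \ref{p:pos} so that $\sup q_k/q_0=1$. For each local section $\sigma$, the functions $q_k(\sigma)$ are locally uniformly bounded and satisfy $dd^cq_k(\sigma)\geq-\varepsilon_kq_k(\sigma)\omega$. After passing to a subsequence, the $q_k$ converge in $L^1$ to a bounded semipositive form $q$ on $E^\vee$ such that every $q(\sigma)$ is psh. The sub-mean value inequality shows that $q\neq0$.

In a local frame, convolve the matrix of $q$ with a smoothing kernel and add a small multiple of the identity. This approximates $q$, boundedly and almost everywhere, by smooth Griffiths seminegative metrics. Exterior powers of these metrics are again seminegative. So for each $p$ the function $\log\bigwedge^pq$ on the total space of $\bigwedge^pE^\vee$ agrees almost everywhere with a psh function or with $-\infty$. In particular, $q$ has constant rank $s\geq1$ almost everywhere.

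\emph{Step 2: the kernel of $q$ is coherent.} If $s=\operatorname{rk}E$, put $S=E$. Otherwise, let $\Psi$ be the psh representative of $\log\bigwedge^sq$. On almost every fibre we have
\[
\Psi(\xi)=\log|\langle\xi,v_x\rangle|^2,
\]
where $v_x\in\bigwedge^sE_x$ is decomposable and represents $(\ker q_x)^\perp$. By (F3), the non-integrability locus of $e^{-\Psi}$ defines an analytic subset $A$ of the bundle of lines in $\bigwedge^sE^\vee$. For almost every $x$, the fibre $A_x$ contains the hyperplane $v_x^\perp$ by Fubini's theorem, and is contained in it by (F3).

Thus the part of $A$ that dominates $X$ is a divisor of degree one on the general fibre. It is defined by a rank one subsheaf of $\bigwedge^sE$, which is generically decomposable. This gives a saturated subsheaf $S\subseteq E$ of rank $s$ with $\ker q=S^\perp$ almost everywhere.

\emph{Step 3: the determinant is flat.} The sheaf $S$ is reflexive, and it is a subbundle on an open set $X'$ whose complement is analytic of codimension at least two. On $X'$, the form $q$ descends to $S^\vee$. If $\tau$ is a local generator of $\det S$, then $\log\det q(\tau^{-1})$ is psh on $X'$, and so extends across $X\setminus X'$. Its $dd^c$ is a global positive current $T$.

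Proposition \ref{p:pos} for $\bigwedge^sE^\vee$ gives forms $q'_k$ on $\bigwedge^sE$. The current $T_k=dd^c\log q_k'(\tau)$ is globally defined, and $T_k\geq-\varepsilon_k'\omega$ with $\varepsilon'_k\to0$. The sum $T+T_k$ is the $dd^c$ of a global function. Hence
\[
\int_XT\wedge\Omega\leq\varepsilon_k'\int_X\omega\wedge\Omega\to0,
\]
and $T=0$.

\emph{Step 4: the metric is flat.} Let $Q$ be the matrix of $q$ in a local frame of $S^\vee$ on $X'$. Since $Q$ is locally bounded and $\log\det Q$ is pluriharmonic, $Q^{-1}$ is locally bounded. The entries of $Q$ are linear combinations of bounded psh functions, so they lie in $W^{1,2}_{\mathrm{loc}}$. The convolutions $Q_\delta$ therefore satisfy $Q_\delta^{-1}\partial Q_\delta\to Q^{-1}\partial Q$ in $L^2_{\mathrm{loc}}$.

The curvature of $Q_\delta$ is Griffiths seminegative, so its coefficients are bounded by a constant times the trace of $dd^c\log\det Q_\delta$. These positive forms tend to zero weakly, hence locally in mass. Thus $\bar\partial(Q^{-1}\partial Q)=0$, and $Q$ is smooth and flat.

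So $S|_{X'}$ is unitary flat. As $\pi_1(X')=\pi_1(X)$, it extends to a unitary flat bundle on $X$, which equals $S$ by reflexivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
By Lemma \ref{l:free}, $E$ is locally free. We argue by induction on the rank, and use Lemma \ref{l:basic}(2) to pass to equivariant covers.

Suppose $E\neq0$, and let $S$ be given by Proposition \ref{p:sub}. By Theorem \ref{t:pi}, the closure of its monodromy group is a virtually nilpotent compact Lie group, so its identity component is a torus. After a cover, $S$ is a sum of unitary flat line bundles.

The set of unitary flat line bundles $L$ with $\operatorname{Hom}(L,E)\neq0$ is now non-empty. It is finite by Lemma \ref{l:zero}, and it is mapped into itself by $f^*$. So $(f^a)^*L\cong(f^b)^*L$ for such an $L$ and some $a>b$. Isomorphic unitary flat line bundles have the same character. Hence the character of $L$ is trivial on the image of $f^a_*-f^b_*$ in $H_1(X,\mathbb Z)$. This image has finite index by Lemma \ref{l:H1}, so $L$ is torsion.

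After another cover we have $H^0(X,E)\neq0$. By Lemma \ref{l:zero}, $H^0(X,E)\otimes\cO_X$ is a subbundle of $E$. It is $\iota$-invariant, because $\iota^{-1}\circ f^*$ is an injective, hence bijective, endomorphism of $H^0(X,E)$. Apply the induction hypothesis to the quotient.
\end{proof}

\section{The algebraic reduction: Proofs of Theorem \ref{t:main} and Corollary \ref{c:nil}}\label{s:main}

\begin{proposition}\label{p:flag}
Let $E\subseteq T_X$ be a coherent subsheaf of rank $e\geq1$, closed under the Lie bracket, such that $df$ induces an isomorphism $E\cong f^*E$. After an $f$-equivariant finite \'etale cover, the following hold.
\begin{enumerate}
\item The bundle $E$ has a flag $(E_i)$ as in Theorem \ref{t:main}(2), and
\begin{equation}\label{e:inv}
\|(df^k|_E)^{-1}\|\leq Ck^e|\lambda_e|^{-k}
\end{equation}
uniformly on $X$, for any smooth metric on $E$.
\item The projection $\theta_i\colon E_i\to E_i/E_{i-1}=\cO_X$ is closed along the leaves of $E_i$.
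\item Every $e$-dimensional leaf of $E$ has universal cover $\C^e$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{t:flat}, we may assume that $E$ has an invariant filtration with trivial quotients. On each quotient $df$ acts by a constant matrix. Triangularizing these matrices gives an invariant full flag with trivial quotients and constants $\lambda_1,\dots,\lambda_e$.

\emph{Ordering the flag.} The class $c\in H^1(X,\cO_X)$ of the extension $E_{i+1}/E_{i-1}$ satisfies $\lambda_{i+1}f^*c=\lambda_ic$. If $|\lambda_i|<|\lambda_{i+1}|$, then $c=0$ by Lemma \ref{l:H1}. In that case $E_{i+1}/E_{i-1}$ is trivial, and $df$ acts on it by a constant matrix with distinct eigenvalues. So we can exchange the two steps. We may thus assume $|\lambda_1|\geq\dots\geq|\lambda_e|$.

In a global smooth frame adapted to the flag, $df|_E$ is a bounded triangular matrix with diagonal $(\lambda_i)$. This gives \eqref{e:inv}, and also $\|(df^k|_E)^{-1}\|\geq C^{-1}|\lambda_e|^{-k}$ at every point. Let $\Sigma$ be the proper analytic subset where the bundle map $E\to T_X$ is not injective. The norms of $E$ and $T_X$ are comparable on compact subsets of $X\setminus\Sigma$. Lemma \ref{l:branch} with $Z=\Sigma$ therefore gives $|\lambda_e|^{-k}\leq C\rho^k$. Hence $|\lambda_e|>1$.

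\emph{Closedness.} We use descending induction on $i$. Suppose that $E_i$ is closed under the bracket. The leafwise differential $d\theta_i$ is a holomorphic section of $\bigwedge^2E_i^\vee$, and $f^*d\theta_i=\lambda_i\,d\theta_i$. The flag induces an invariant filtration of $\bigwedge^2E_i^\vee$ with trivial quotients. So every eigenvalue of $f^*$ on its global sections has the form $\lambda_a\lambda_b$ with $a<b\leq i$. Since $|\lambda_a\lambda_b|>|\lambda_i|$, we get $d\theta_i=0$. Consequently $E_{i-1}=\ker\theta_i$ is closed under the bracket. This proves (1) and (2).

\emph{Uniformization.} Choose smooth sections $v_i$ of $E_i$ with $\theta_i(v_i)=1$. For $a\in\C$, the real vector field associated with $av_i$ is complete on $X$. Its trajectories stay in the leaves of the possibly singular foliation $E_i$.

Let $\widetilde L$ be the universal cover of an $e$-dimensional leaf. We construct, for $i=e,\dots,0$, a surjective holomorphic submersion $p_i\colon\widetilde L\to\C^{e-i}$ whose fibres are the leaves of $E_i$ in $\widetilde L$ and are simply connected. The map $p_e$ is constant.

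Suppose $p_i$ is given, with $i\geq1$. On each fibre, $\theta_i$ has a primitive. The fields $av_i$ are complete lifts of the constant fields on $\C$, so this primitive is a smooth fibre bundle onto $\C$. As $\C$ is contractible, its level sets are connected and simply connected. They are the leaves of $E_{i-1}$. Normalizing the primitives along local holomorphic sections of $p_i$ makes them holomorphic on the preimages of small open sets. Their differences form a cocycle in $\cO_{\C^{e-i}}$, which is a coboundary. So there is a global holomorphic fibrewise primitive $z_i$, and we put $p_{i-1}=(p_i,z_i)$.

The final map $p_0\colon\widetilde L\to\C^e$ is a bijective submersion, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume $e\geq1$. Let $\cF\subseteq T_X$ be the saturated subsheaf of fields annihilating $\cM(X)$. Since $f^*\cM(X)\subseteq\cM(X)$ and $f$ is flat, $df$ induces a generically bijective morphism $\cF\to f^*\cF$.

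A non-horizontal prime divisor is a component of the zero divisor of a meromorphic function, so $\cF$ is tangent to it. A horizontal prime divisor is generically transverse to $\cF$.

Let $P$ be a prime divisor and $P'=f(P)$. Near a general point of $P$, the finite map $f$ has the form $(t,w)\mapsto(t^m,w)$, where $t=0$ defines $P$ in the source and $P'$ in the target. Also, $\cF$ is a subbundle of $T_X$ near general points of $P$ and $P'$.

Suppose that $P$ is not horizontal. Then $\cF|_P\subseteq T_P$, and $df$ is injective on $T_P$ at a general point. So $\cF\to f^*\cF$ is an isomorphism there, and $\cF$ is tangent to $P'$. Hence $P'$ is not horizontal, and $E_X=\cF$ near general points of $P$ and $P'$.

Suppose that $P$ is horizontal. Then so is $P'$, since a meromorphic function vanishing on $P'$ pulls back to one vanishing on $P$. At a general point of $P$, the differential is an isomorphism $T_X(-\log P)\to f^*T_X(-\log P')$. It identifies the saturated subsheaves $E_X$ and $f^*E_X$ of these two sheaves.

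In both cases $df$ induces an isomorphism $E_X\to f^*E_X$ at a general point of $P$. Both sheaves are reflexive, so it does so on all of $X$. Now (1) follows from Lemma \ref{l:free}. The sheaf $E_X$ is closed under the bracket, and its formation commutes with finite \'etale covers. So (2) follows from Proposition \ref{p:flag}.

For (3), let $V\subseteq X$ be the closure of a general fibre, and let $\Sigma$ be the locus where $E_X\to T_X$ is not injective. The set $V\setminus\Sigma$ is connected, analytic of dimension $e$, and tangent to the regular foliation $E_X$ on $X\setminus\Sigma$. It is therefore a single leaf. Passing to a finite \'etale cover does not change its universal cover, so Proposition \ref{p:flag}(3) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nil}]
By the ramification formula and Lemma \ref{l:basic}(3), $f$ is \'etale. So Proposition \ref{p:flag} applies to $E=T_X$, and \eqref{e:inv} shows that $f$ is expanding. By \cite[Theorem A]{Zha26}, every holomorphic expanding map of a compact connected complex manifold is biholomorphically conjugate to an affine expanding endomorphism of a complex infra-nilmanifold.
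\end{proof}

\section{Vanishing irregularity and rational connectedness: Proof of Theorem \ref{t:irr}}\label{s:irr}

A rationally connected projective manifold is simply connected and has $H^i(\cO)=0$ for $i>0$. Both properties are bimeromorphic invariants of compact manifolds, which gives one implication. For the converse, assume that $\widehat q(X)=0$. This assumption is inherited by finite \'etale covers.

\begin{lemma}\label{l:rc}
The base $Y$ of the algebraic reduction is rationally connected.
\end{lemma}

\begin{proof}
Let $Y\dashrightarrow Z$ be the MRC fibration, with $Z$ smooth and projective, and suppose that $\dim Z>0$. Then $K_Z$ is pseudo-effective \cite{GHS03,BDPP13}. The MRC fibration is functorial for dominant maps \cite[IV.5.5]{Kol96}, so $f^*$ preserves the subfield $\cM(Z)$.

Let $\cS\subseteq\Omega^1_X$ be the saturated subsheaf generated by the differentials of $\cM(Z)$. It satisfies the Frobenius condition, and $\det\cS$ is pseudo-effective. The natural morphism $f^*\cS\to\cS$ is generically bijective. Its determinant has no zeros by Lemma \ref{l:basic}(3), so it is an isomorphism. By Theorem \ref{t:flat} and the vanishing of $H^1(\cO)$, we may assume after a cover that $\cS$ is trivial, say of rank $s$.

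Let $\alpha\in H^0(X,\cS)$ be an eigenvector of $f^*$ whose eigenvalue $\lambda$ has the least modulus. Where $\cS$ is a subbundle of $\Omega_X^1$, write $d\alpha=\sum\alpha_j\wedge\beta_j$, with $(\alpha_j)$ a basis of $H^0(X,\cS)$ and the $\beta_j$ smooth. Apply Lemma \ref{l:branch} to the complement of this open set. For the resulting branches, $\psi^*$ acts on $H^0(X,\cS)$ as the inverse of $(f^k)^*$. Hence, for almost every $y$,
\[
|d\alpha|(y)=|\lambda|^k|\psi^*d\alpha|(y)\leq C|\lambda|^k\cdot k^s|\lambda|^{-k}\cdot\rho^k\longrightarrow0 .
\]
So $\alpha$ is closed and $\bar\alpha$ is $\bar\partial$-closed. Since $H^1(X,\cO_X)=0$, we have $\bar\alpha=\bar\partial h$ for a smooth function $h$. Then $\partial\bar\partial h=0$, so $h$ is constant and $\alpha=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:irr}]
By Lemma \ref{l:rc}, it remains to show that $e=0$. Suppose $e>0$. We replace $X$ by a cover as in Theorem \ref{t:main}(2), and $Y$ by the base of its algebraic reduction, which is again rationally connected.

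Since $H^1(X,\cO_X)=0$, the bundle $E_X$ is trivial. Let $G$ be the simply connected complex Lie group integrating $H^0(X,E_X)$. It acts on $X$ and fixes $\cM(X)$. The map $f$ is equivariant with respect to an automorphism of $G$.

Resolve the graph of $X\dashrightarrow Y$ equivariantly \cite{Wlo09}. We obtain a modification $\widehat X\to X$, a holomorphic map $\pi\colon\widehat X\to Y$ with connected fibres, and a $G$-invariant simple normal crossing divisor $B$. We take $B$ to contain the exceptional locus and all orbits of dimension less than $e$. Choose an affine open set $Y^\circ\subseteq Y$ over which $\widehat X$ and all strata of $B$ are smooth, and put
\[
U=\pi^{-1}(Y^\circ)\setminus B .
\]
We regard $U$ also as a Zariski open subset of $X$. The map $U\to Y^\circ$ is a smooth fibre bundle, and each fibre $U_y$ is a $G$-orbit.

Write $\theta=\theta_e$ and $\lambda=\lambda_e$ as in Proposition \ref{p:flag}. The classes $s(y)=[\theta|_{U_y}]$ form a smooth section of the flat bundle with fibres $H^1(U_y,\C)$.

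\emph{Step 1: $s\neq0$.} The generating vector fields are holomorphic on $\widehat X$ and independent off $B$. So $\theta$ is a meromorphic relative form with poles only along $B$. There is therefore an $m$ such that, for general $y$, any primitive of $\theta|_{U_y}$ is a non-constant section of $\cO(mB)$ on $\pi^{-1}(y)$.

The sheaf $\pi_*\cO(mB)$ has rank one. Indeed, $Y$ is projective, so otherwise two independent sections of an ample twist would give a meromorphic function on $\widehat X$ that is non-constant on the general fibre. Thus $s(y)\neq0$ for general $y$.

\emph{Step 2: $s$ is flat.} Apply Lemma \ref{l:branch} to $X\setminus U$, and let $K\subseteq U$ be the resulting compact set. For almost every $x\in U$, the branches $\psi_k$ near $x$ descend to local biholomorphisms $h_k$ of $Y^\circ$ near $y=\pi(x)$. They satisfy $h_k(y)\in\pi(K)$ and $\|dh_k(y)\|\leq C\rho^k$.

For $y'$ near $y$, the map $f^k\colon U_{h_k(y')}\to U_{y'}$ is a finite equivariant map between orbits, hence an unramified covering. Its pullback on $H^1$ is injective, hence bijective, and it is flat in $y'$. The inverse $\tau_k$ is given by averaging forms over the sheets.

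We claim that $\|\tau_k\|\leq Ck^e|\lambda|^{-k}$ at $y$. Locally over $Y^\circ$, a flat basis of $H^1$ is represented by closed smooth forms with logarithmic poles along $B$. The generating fields are tangent to $B$. So, over $\pi(K)$, these forms are uniformly bounded as sections of $E_X^\vee$. By \eqref{e:inv}, their averages on $U_y$ are bounded by $Ck^e|\lambda|^{-k}$. Integrating over a fixed basis of loops in $U_y$ proves the claim.

Since $f^*\theta=\lambda\theta$, we have $s=\lambda^k\tau_k(s\circ h_k)$ near $y$. Differentiating gives
\[
\|\nabla s(y)\|\leq Ck^e\rho^k\longrightarrow0 .
\]
So $s$ is flat. By Step 1, the monodromy fixes a non-zero class, and hence a non-zero rational class $s_0\in H^1(U_y,\Q)$.

\emph{Step 3: $s_0$ extends to $U$ after shrinking $Y^\circ$.} In the Leray spectral sequence, the obstruction is a class $c\in H^2(Y^\circ,\Q)$ whose pullback to $U$ is zero. Let $W\subseteq Y\setminus Y^\circ$ be a prime divisor, and choose a prime divisor $\widehat W\subseteq\widehat X$ with image $W$. On suitable Zariski open subsets of $\widehat W$ and $W$,
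\[
0=\operatorname{Res}_{\widehat W}(\pi^*c)=\operatorname{mult}_{\widehat W}(\pi^*W)\cdot\pi^*\operatorname{Res}_W(c)
\]
in $H^1(\,\cdot\,,\Q)$. The map between these open sets induces a homomorphism of fundamental groups with image of finite index. So $\operatorname{Res}_W(c)=0$.

It follows that $c$ extends over the complement of a subset of codimension two, and hence over $Y$. Since $H^2(Y,\cO_Y)=0$, the extension is a combination of divisor classes. It therefore vanishes on a smaller affine open set.

\emph{Step 4: conclusion.} Now $U$ is the complement of a divisor $\sum B_j$ in $\widehat X$, and there is an exact sequence
\[
H^1(\widehat X,\Q)\to H^1(U,\Q)\to\bigoplus_j\Q\cdot B_j\to H^2(\widehat X,\Q).
\]
We have $H^1(\widehat X,\cO)=0$. By the exponential sequence, $H^1(\widehat X,\Q)=0$, and every divisor with zero rational class has a principal multiple. So $H^1(U,\Q)$ is spanned by the classes $\frac1{2\pi i}d\log h$ of meromorphic functions $h$ on $\widehat X$ that are invertible on $U$. These functions come from $Y$, so they are constant on $U_y$. Hence $s_0=0$, a contradiction.
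\end{proof}

\section{Examples}\label{s:ex}

\begin{example}\label{e:bundle}
Let $X\to Y$ be a principal bundle under an elliptic curve, with $Y$ projective. Suppose that $f\colon X\to X$ covers an int-amplified endomorphism $g$ of $Y$ and is equivariant for multiplication by an integer $q\geq2$. We check that $f$ is int-amplified.

Let $\vartheta$ be a smooth connection form of type $(1,0)$. Then $f^*\vartheta=q\vartheta+\beta$, where $\beta$ comes from $Y$. Hence
\[
f^*(i\vartheta\wedge\bar\vartheta)\geq\tfrac{q^2}{2}\,i\vartheta\wedge\bar\vartheta-i\beta\wedge\bar\beta .
\]
If $(\omega_Y,u_Y)$ satisfies Definition \ref{d:int} for $g$, then $\omega=A\omega_Y+i\vartheta\wedge\bar\vartheta$ and $u=Au_Y$ satisfy it for $f$ when $A$ is large.

This applies to the Hopf manifold $(\C^n\setminus0)/\langle2\rangle$, $n\geq2$, with $f$ given by $n$ forms of degree $q$ having no non-trivial common zero. It also applies to the Calabi--Eckmann manifolds
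\[
\big((\C^a\setminus0)\times(\C^b\setminus0)\big)/\C,\qquad t\cdot(z,w)=(e^tz,e^{it}w),\quad a,b\geq2,
\]
with $f$ given by such a system of degree $q$ on each factor. These maps are ramified, and $E_X\cong\cO_X$. A Calabi--Eckmann manifold is simply connected and not Moishezon. So the implication (3)$\Rightarrow$(1) of \cite[Corollary 1.4]{MZ26} fails without the K\"ahler assumption.
\end{example}

\begin{example}
Let $X$ be the Kodaira surface obtained as the quotient of $\C^2$ by the maps
\[
(z,w)\mapsto(z+a,\;w+\bar az+b),\qquad a,b\in\mathbb Z[i].
\]
The map $(z,w)\mapsto(2z,4w)$ descends to an endomorphism $f$. It multiplies the global forms $dz$ and $dw-\bar z\,dz$ by $2$ and $4$, so it is int-amplified with $u=0$. The group $\pi_1(X)$ is nilpotent and not virtually abelian. We have $T_X\cong f^*T_X$. However, $T_X$ is not trivial on any finite \'etale cover, because a compact complex surface with trivial tangent bundle is a torus.
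\end{example}

\begin{thebibliography}{BDPP13}

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[Dem12]{Dem12} J.-P.~Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem[DPS94]{DPS94} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

\bibitem[DS10]{DS10} T.-C.~Dinh and N.~Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. \textbf{1998}, Springer, 2010, 165--294.

\bibitem[Fak03]{Fak03} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

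\bibitem[FF79]{FF79} G.~Fischer and O.~Forster, \emph{Ein Endlichkeitssatz f\"ur Hyperfl\"achen auf kompakten komplexen R\"aumen}, J. Reine Angew. Math. \textbf{306} (1979), 88--93.

\bibitem[FN05]{FN05} Y.~Fujimoto and N.~Nakayama, \emph{Compact complex surfaces admitting non-trivial surjective endomorphisms}, Tohoku Math. J. \textbf{57} (2005), 395--426.

\bibitem[Fra70]{Fra70} J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{14} (1970), 61--93.

\bibitem[Gau77]{Gau77} P.~Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris \textbf{285} (1977), 387--390.

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[Gro81]{Gro81} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981), 53--73.

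\bibitem[HIM22]{HIM22} G.~Hosono, M.~Iwai and S.~Matsumura, \emph{On projective manifolds with pseudo-effective tangent bundle}, J. Inst. Math. Jussieu \textbf{21} (2022), 1801--1830.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LS77]{LS77} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. \textbf{156} (1977), 73--83.

\bibitem[Men20]{Men20} S.~Meng, \emph{Building blocks of amplified endomorphisms of normal projective varieties}, Math. Z. \textbf{294} (2020), 1727--1747.

\bibitem[MZ26]{MZ26} S.~Matsumura and G.~Zhong, \emph{Positivity of compact K\"ahler varieties admitting an int-amplified endomorphism}, arXiv:2609.09869.

\bibitem[Rau15]{Rau15} H.~Raufi, \emph{Singular hermitian metrics on holomorphic vector bundles}, Ark. Mat. \textbf{53} (2015), 359--382.

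\bibitem[UY86]{UY86} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

\bibitem[Vu20]{Vu20} D.-V.~Vu, \emph{Equilibrium measures of meromorphic self-maps on non-K\"ahler manifolds}, Trans. Amer. Math. Soc. \textbf{373} (2020); arXiv:1901.04775.

\bibitem[W{\l}o09]{Wlo09} J.~W{\l}odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of G\"okova Geometry-Topology Conference 2008, 2009, 31--63.

\bibitem[Yos21]{Yos21} S.~Yoshikawa, \emph{Structure of Fano fibrations of varieties admitting an int-amplified endomorphism}, Adv. Math. \textbf{391} (2021), Paper No. 107964.

\bibitem[Zha26]{Zha26} J.~Zhang, \emph{Holomorphic expanding maps}, arXiv:2610.01525.

\end{thebibliography}

\end{document}
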